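\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,geometry}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\MI}{\mathrm{I}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{Sliding Window List Decoding of Convolutional and \\ Linear Tree Codes up to Their Full Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A convolutional code with relative column distance $\delta$ corrects a fraction $\delta$ of erasures in sliding windows, but only a fraction $\delta/2$ of errors. It is shown in this work that the factor of two disappears under list decoding. For every linear tree code (that is, every possibly time-varying convolutional code of unbounded memory) over any finite field, and for every $\rho<\delta$, only subexponentially many codewords differ from a given word in at most a fraction $\rho$ of every window. The statement is false for linear block codes and for nonlinear tree codes. It follows that every linear tree code corrects random errors of any probability $p<\delta$, with error probability exponentially small in the delay. In particular, every linear tree code on the Gilbert--Varshamov bound achieves both Shannon capacity and list-decoding capacity. The theorem also gives the exact asymptotic trade-off between the rate and the column distances of locally repairable convolutional codes over a fixed field. The proof uses the polynomial Freiman--Ruzsa theorem and the FKG inequality.
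\end{abstract}

\section{Introduction}

Column distances measure what a convolutional code can do inside a window. If they grow with relative slope $\delta$, then a sliding window repairs a fraction $\delta$ of erasures \cite{trs}. This is the global repair mechanism of the locally repairable convolutional codes (LRCCs) of Mart\'inez-Pe\~nas and Napp \cite{mpn}. The same parameter defines the tree codes of interactive communication \cite{schulman,pudlak}, and it controls the reliability of causal codes on noisy channels \cite{sahai,sukhavasi}.

For errors, distance $\delta$ guarantees much less. Unique decoding stops at $\delta/2$. List decoding is guaranteed up to the Johnson radius $(1-\frac1q)\bigl(1-\sqrt{1-q\delta/(q-1)}\bigr)$, which is close to $\delta/2$ when $\delta$ is small. A random code, in contrast, can be list decoded, and corrects random errors, all the way up to its distance. In this work we show that, for linear tree codes, this behaviour has nothing to do with randomness. It follows from the distance alone.

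\begin{example}
Take any binary linear tree code of rate $1/2$ on the Gilbert--Varshamov (GV) bound, so that $\delta\approx0.110$. Half the distance is $0.055$ and the Johnson radius is $0.058$. By Theorem \ref{main} and Corollary \ref{random}, the code has subexponential lists, and corrects random errors, up to $0.110$. This is the Shannon limit for rate $1/2$.
\end{example}

\begin{example}
Nothing similar holds for linear block codes. Over $\F_{256}$, algebraic geometry codes of rate $1/2$ have relative distance about $0.43$ \cite{tvz}. By counting, every code of this rate has exponential lists at radius $0.39$.
\end{example}

The main result is Theorem \ref{main}: the sliding-window list-decoding radius of a linear tree code is at least its relative distance. It needs no time invariance and no assumption on the dual code. We draw two consequences. Corollary \ref{gv} determines the largest relative distance of linear tree codes of a given rate, with or without locality. It is the fixed-field counterpart of the Singleton-type bound of \cite{mpn}, which is attained there over very large fields. Corollary \ref{random} shows that distance $\delta$ implies anytime reliability on the $q$-ary symmetric channel for all $p<\delta$. These results are combinatorial, and we do not give an efficient decoder.

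We now place these results among earlier work. For block codes, list decodability implies reliability against random errors \cite{psw}, so distance gives reliability up to the Johnson radius; see \cite{kh} for later work in this direction. List-decodable tree codes were introduced in \cite{be}, and anytime reliable linear codes were obtained in \cite{sukhavasi}, in both cases by random choice. Our results apply to every linear tree code, including explicit ones \cite{wang}. The GV lower bound on column distances is classical \cite{jz}. The published asymptotic upper bounds that we know, such as Aaltonen's \cite{aaltonen}, are analogues of block bounds and do not meet it. Field-size bounds for exactly optimal column distances are given in \cite{chen,sqf}. The GV-type bound with locality is due to \cite{tbf,btv}, and block codes can exceed it \cite{btv}. Our main tool is the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{ggmt1,ggmt2}. It was applied to the capacity of Reed--Muller codes in \cite{assv}.

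Section \ref{prelim} fixes notation. Section \ref{results} states the theorem and proves its corollaries. In Section \ref{lists} we bound list sizes by a potential attached to subcodes, and in Section \ref{light} we show that a positive potential forces a codeword of low weight. Section \ref{further} discusses finite memory, nonlinear codes and open questions. One lemma on block codes is proven in Appendix \ref{app}.

\section{Preliminaries on Tree Codes}\label{prelim}

Let $\F=\F_q$. Logarithms, entropies $H$ and mutual informations $\MI$ are in base $q$. We work with additive subgroups of $\F^N$ and their quotients, and we write $\dim D=\log|D|$.

\subsection{Column Distances}

\begin{definition}
An $(n,k)$ \emph{linear tree code} is the set $\C$ of all sequences of blocks $c_t=\sum_{s\le t}u_sG_{s,t}\in\F^n$, for $t\ge0$, where the $u_s$ range over $\F^k$, the matrices $G_{s,t}\in\F^{k\times n}$ are fixed, and each $G_{t,t}$ has rank $k\ge1$. Its rate is $R=k/n$. It is \emph{time-invariant} if $G_{s,t}=G_{t-s}$.
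\end{definition}

\begin{definition}
The \emph{$j$th column distance} $\mathrm d_j^c$ is the least weight of $(c_t,\dots,c_{t+j})$, over all $t$ and all $c\in\C$ whose first nonzero block is $c_t$. We denote by $\underline\delta(\C)$ and $\overline\delta(\C)$ the lower and upper limits of $\mathrm d_j^c/(n(j+1))$.
\end{definition}

\subsection{Truncations and States}\label{states}

An \emph{interval} $I$ is the set of coordinates of some consecutive blocks, and its length $|I|$ counts coordinates. We write $\Pa(M)$ for the partition of the ambient interval into consecutive intervals of length $M$. For a word $c$, we write $c_W$ for its restriction to $W$, and $c_{<W}$ for its part before $W$.

For a group of words $D$, let $D|_W=\{c_W: c\in D\}$ be its \emph{projection}, and let $D_W=\{c_W:c\in D,\ c_{<W}=0\}$ be its \emph{truncation}. For any partition into intervals, $\dim D=\sum_W\dim D_W$. In particular, $\dim\C_I=R|I|$.

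Let $c$ lie in a fixed coset of $D$. Its \emph{state} on $W$ is $S_W=c_W+D_W$. This is the set of all possible continuations of $c_{<W}$ to $W$. Hence it is a function of $c_W$, and also a function of $c_{<W}$.

Let $W\subseteq I$, and let $W^-$ be the part of $I$ before $W$. Taking continuations defines a surjective homomorphism $T_W:D_{W^-}\to(D_I|_W)/D_W$. Fix a base point in each coset of $D_{W^-}$, and let $x_0$ be the one in $S_{W^-}$. We split the state into a \emph{far} and a \emph{near} part,
\begin{equation}\label{split}
S_W=X_W+Y_W,\qquad Y_W=T_W(c_{W^-}-x_0).
\end{equation}
Then $X_W$ is the set of continuations of $x_0$ inside $S_{W^-\cup W}$. Thus the pair $(S_{W^-},X_W)$ and the state $S_{W^-\cup W}$ determine each other, and they are functions of $c_{<I}$.

\subsection{Entropy and Weight Enumerators}

If $X,Y_1,\dots,Y_h$ are independent and the $Y_i$ have the same law, the Kaimanovich--Vershik inequality \cite{kv} (see also \cite[App.~A]{ggmt1}) gives
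\begin{equation}\label{kv}
H(Y_1+\dots+Y_h)\le H(X+Y_1+\dots+Y_h)\le H(X)+h\bigl(H(X+Y_1)-H(X)\bigr).
\end{equation}

\begin{lemma}[\cite{ggmt1,ggmt2}]\label{pfr}
Let $X,Y$ be possibly dependent random variables in a quotient group of $\F^m$. Put $S=X+Y$ and $\omega=3\MI(X;Y)+2H(S)-H(X)-H(Y)$. There are subgroups $V(s)$ such that
$$H(Y\bmod V(S)\mid S)\le C\omega\quad\text{and}\quad\E\dim V(S)\le H(Y)+C\omega,$$
where $C$ depends only on $q$.
\end{lemma}
\begin{proof}
Let $d[X;Y]=H(X'-Y')-\frac12H(X)-\frac12H(Y)$, for independent copies $X',Y'$. Let $X_s,Y_s$ have the laws of $X,Y$ given $S=s$. The entropic Balog--Szemer\'edi--Gowers lemma \cite[Lemma A.2]{ggmt1} states that the average of $d[X_s;Y_s]$ is at most $\omega$. The polynomial Freiman--Ruzsa theorem \cite[Th.~1.3]{ggmt2} gives a subgroup $V=V(s)$, with uniform variable $U_V$, such that $d[Y_s;U_V]=O_q(d[X_s;Y_s])$. Now $d[Y_s;U_V]=H(Y_s\bmod V)+\frac12(\dim V-H(Y_s))$, and this is at least $\frac12|\dim V-H(Y_s)|$. Both claims follow.
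\end{proof}

For a subgroup $L\subseteq\F^m$ and $t\in[0,\infty)^m$, define
$$\varphi_L(t)=\log\sum_{x\in L}\ \prod_{i:\,x_i\ne0}q^{-t_i}.$$
This function is convex, and its partial derivatives lie in $[-1,0]$. Let $L^E$ be the group of words of $L$ supported in $E$, and let $\pi_t$ be the law of a random set that contains each $i$ independently with probability $q^{-t_i}$. Then
\begin{equation}\label{erasure}
q^{\varphi_L(t)}=\sum_E\pi_t(E)\,|L^E|.
\end{equation}
A coset of $L$ has at most $|L^E|$ words supported in $E$, so the corresponding sum over any coset is at most $q^{\varphi_L(t)}$. In particular,
\begin{equation}\label{coset}
0\le\varphi_L-\varphi_{L'}\le\dim(L/L')\qquad\text{if }L'\subseteq L.
\end{equation}

\section{List Decoding up to the Distance}\label{results}

\begin{theorem}\label{main}
Let $\C$ be a linear tree code, let $\rho<\overline\delta(\C)$, let $M$ be a multiple of $n$ and let $\zeta>0$. For every interval $I$ whose length $N$ is a sufficiently large multiple of $M$, and for every $y\in\F^I$,
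$$\bigl|\{c\in\C_I:\ \wt(c_W-y_W)\le\rho M\text{ for all }W\in\Pa(M)\}\bigr|\le q^{\zeta N}.$$
\end{theorem}

Only disjoint windows are constrained here, so the bound also holds when all sliding windows are constrained. The proof occupies Sections \ref{lists} and \ref{light}. We first give the consequences.

For a subspace $A\subseteq\F^n$, put
$$R_A(\rho)=\sup_{0<z\le1}\Bigl(\rho\log z-\frac1n\log\E_{x\in A}\,z^{\wt(x)}\Bigr).$$
For $A=\F^n$ and $\rho\le1-1/q$, this is $1-h_q(\rho)$, where $h_q$ is the $q$-ary entropy function. Following \cite{mpn}, we say that $\C$ is an \emph{LRCC with $(r,\partial)$-locality} if all its blocks lie in a subspace $A$ that has distance at least $\partial$ on each local group. We take the local groups disjoint and of size $b=r+\partial-1$.

\begin{corollary}\label{gv}
If all blocks of $\C$ lie in $A$, then $R\le R_A(\overline\delta(\C))$. Conversely, if $k/n<R_A(\rho)$, there is a time-invariant $(n,k)$ code with blocks in $A$ and $\underline\delta\ge\rho$. In particular, every LRCC with $(r,\partial)$-locality and $\overline\delta=\delta$ satisfies
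$$R\le\sup_{0<z\le1}\Bigl(\delta\log z-\frac1b\log\sum_{e=0}^b\binom bez^e(1-z)^{b-e}q^{-\min\{r,\,b-e\}}\Bigr),$$
and this is sharp whenever an MDS code of length $b$ and dimension $r$ exists over $\F$.
\end{corollary}
\begin{proof}
Let $0<\rho<\overline\delta(\C)$, and let the blocks of $y$ be independent and uniform in $A$. By Cram\'er's theorem, the expected size of the list in Theorem \ref{main} is $q^{(R-R_A(\rho)-o(1))N}$, where $o(1)\to0$ as $M\to\infty$. Hence $R\le R_A(\rho)$, and we conclude by continuity. The case $\overline\delta=0$ is trivial.

The converse is the classical argument. Fix $G_0$ of rank $k$ with rows in $A$, and choose the rows of $G_1,G_2,\dots$ uniformly in $A$. For an input with $u_0\ne0$, the blocks $c_1,\dots,c_j$ are independent and uniform in $A$. Thus $\Pr[\mathrm d_j^c\le\rho nj]\le q^{k(j+1)-R_A(\rho)nj}$, which is summable in $j$.

Finally, the projection of $A$ outside a set $E$ has size $|A|/|A^E|$. For an LRCC, its dimension is at most $\sum_\Gamma\min\{r,|\Gamma\setminus E|\}$, where $\Gamma$ runs over the local groups. Equality holds for a product of MDS codes. Now use (\ref{erasure}).
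\end{proof}

\begin{corollary}\label{random}
Let $\C$ be a linear tree code, used on the $q$-ary symmetric channel with error probability $p<\underline\delta(\C)$. There are $K,\alpha>0$ such that, for all $t$ and $j$, the blocks $c_0,\dots,c_t$ can be decoded from the received blocks $0,\dots,t+j$ with error probability at most $Kq^{-\alpha j}$.
\end{corollary}
\begin{proof}
It suffices to decode the first block of $c\in\C_I$ from the received word $y\in\F^I$, with error probability exponentially small in $N=|I|$. Indeed, we may then decode the blocks in order, subtracting the contribution of those already found, and the error probabilities form a geometric series.

Note that $p<1-1/q$ by Corollary \ref{gv}. Choose $\sigma>0$ and $\rho$ with $p+\sigma<\rho<\underline\delta(\C)$. The decoder puts each coordinate in a set $E$ with probability $\sigma$, and obtains $y'$ by replacing the symbols of $y$ in $E$ with uniform ones. It lists the words of $\C_I$ that are within distance $\rho M$ of $y'$ on all but a fraction $\zeta$ of the windows in $\Pa(M)$. It outputs a member of the list that is closest to $y$ on $E$.

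Condition on $c$ and $y'$. The coordinates are still independent, each lies in $E$ with probability at least $\sigma/q$, and on $E$ the word $y$ is a fresh channel output. By the Chernoff bound, a fixed word $c'$ is at least as close as $c$ with probability at most $\lambda^{\wt(c-c')}$, where $\lambda=\lambda(q,p,\sigma)<1$. If the first blocks differ, then $\wt(c-c')\ge\rho N$ for large $N$. Choose $\zeta$ with $\lambda^\rho=q^{-4\zeta}$, and then $M$ large. The list contains $c$ except with exponentially small probability. By Theorem \ref{main}, its size is at most $2^{N/M}q^{\zeta N}q^{\zeta N}\le q^{3\zeta N}$. A union bound ends the proof.
\end{proof}

Thus a code with $R=1-h_q(\underline\delta)$ is reliable on every $q$-ary symmetric channel with $p<1-1/q$ and capacity above $R$. It also has subexponential lists at every radius below the list-decoding capacity radius $h_q^{-1}(1-R)$.

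\section{List Sizes and the Potential of Subcodes}\label{lists}

\subsection{Counting Words in Cosets}

Let $g=\prod_{B\in\Pa(m)}g_B$, where each $g_B:\F^B\to[0,1]$ has maximum at least $q^{-m}$. For a group $L$ of words on a union of such $B$, let $Z(L)$ be the largest sum of $g$ over a coset of $L$. If a random word $x$ lies in a fixed coset of $L$, then by Jensen's inequality
\begin{equation}\label{gibbs}
H(x)+\E\log g(x)\le\log Z(L).
\end{equation}

The next proposition says that a code has no more weight than a random code with the same dimension and window projections as one of its subcodes. We will use it twice.

\begin{proposition}\label{count}
For $\xi,\eta\in(0,1)$ there is $J=J(q,\xi,\eta)$ with the following property. Let $m\mid M_1\mid\dots\mid M_J\mid N$, let $g$ be as above, and let $D\subseteq\F^N$ be a subgroup. Then there are indices $a<b<e\le J$ and subgroups $D^I\subseteq D_I$, for $I\in\Pa(M_b)$, such that
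$$\sum_{K\in\Pa(M_e)}\log Z(D_K)\le\sum_{W\in\Pa(M_a)}\bigl(\log Z(L_W)-\dim L_W\bigr)+\dim D-(1-\eta)\Delta+\xi N.$$
Here $L_W=D^I|_W$ for $W\subseteq I$, and $\Delta=\dim D-\sum_I\dim D^I$.
\end{proposition}
\begin{proof}
Fix $\xi'$ small in terms of $q,\xi,\eta$. The symbols $\approx$, $\lesssim$ and $\gtrsim$ allow an error $O_q(\xi'N/\eta)$.

\emph{Step 1: Choice of scales.} Let $Q(I)$ be the maximum of $\log Z(D')-\eta\dim D'$ over subgroups $D'\subseteq D_I$. Summing over one window at a time gives $Z(D')\le\prod_WZ(D'_W)$. So $Q$ is subadditive, and $Q_i=\sum_{I\in\Pa(M_i)}Q(I)$ is a non-increasing sequence in $[-N,N]$. If $J$ is large, there is a run of consecutive indices, as long as we wish, on which $Q_i$ varies by at most $\xi'N$. Let $e$ be its last index.

For each $K\in\Pa(M_e)$, choose a subgroup and a coset that attain $Q(K)$. Let $D^*$ be the product of these subgroups, and let $c$ be random in the product of the cosets, with probability proportional to $g$. States are taken with respect to $D^*$. Put
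$$F(W)=H(c_W\mid c_{<W})+\E\log g(c_W)-\eta\dim D^*_W.$$
For each $\Pa(M_i)$ in the run, $\sum_WF(W)=Q_e\approx Q_i$. By (\ref{gibbs}), $F(W)$ stays at most $Q(W)$ if we replace $H(c_W\mid c_{<W})$ with the larger $H(c_W\mid S_W)$. Hence
\begin{equation}\label{markov}
\sum_WH(c_W\mid S_W)\approx\sum_WH(c_W\mid c_{<W}).
\end{equation}

For $i<i'$ in the run, let $h(i,i')=\sum_{W\in\Pa(M_i)}H(S_W\mid c_{<I})\in[0,N]$, where $W\subseteq I\in\Pa(M_{i'})$. By Ramsey's theorem, there are $a<b<b'$ with $h(a,b)\approx h(a,b')\approx h(b,b')$. Write $h=h(a,b)$. From now on $W\subseteq I\subseteq I'$ have lengths $M_a$, $M_b$ and $M_{b'}$, and unmarked sums run over all $W$.

\emph{Step 2: States have small doubling.} Write $S_W=X_W+Y_W$ as in (\ref{split}), and put $\Sigma_W=(c_{<I'},S_{W^-})$. This is a function of $c_{<I}$. By the chain rule and monotonicity,
$$\sum H(X_W\mid\Sigma_W)=h(b,b'),\quad\sum H(S_W\mid\Sigma_W)\le h(a,b'),\quad\sum H(Y_W\mid\Sigma_W)\ge h(a,b).$$
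Furthermore, using (\ref{markov}) in the last line,
\begin{align*}
\sum H(X_W\mid\Sigma_W,Y_W)&\ge\sum H(S_W\mid c_{<I'},c_{W^-})\\
&\ge\sum\bigl(H(c_W\mid c_{<I'},c_{W^-})-H(c_W\mid S_W)\bigr)\\
&\approx\sum_I\MI(c_I;c_{<I}\mid c_{<I'})\ge h(b,b').
\end{align*}
Thus $\sum\MI(X_W;Y_W\mid\Sigma_W)\approx0$. In general, $H(Y)\le H(X+Y)+\MI(X;Y)$ and $\MI(Y;X+Y)=H(X+Y)-H(X)+\MI(X;Y)$. Therefore
$$\sum H(Y_W\mid\Sigma_W)\approx h\quad\text{and}\quad\sum\MI(Y_W;S_W\mid\Sigma_W)\approx0.$$

Apply Lemma \ref{pfr} for each value of $\Sigma_W$, obtaining subgroups $V(\Sigma_W,s)$. Given $c$, and independently for each $W$, draw $\widetilde S_W$ from the law of $S_W$ given $(\Sigma_W,Y_W)$. Put $V_W=V(\Sigma_W,\widetilde S_W)$ and $U_W=(\widetilde S_W,\,Y_W\bmod V_W)$. The lemma and the estimates above give $\sum\E\dim V_W\lesssim h$ and $\sum\MI(U_W;c\mid\Sigma_W)\approx0$. Since $\Sigma_W$ is a function of $c_{<I}$, which is a function of $c$, we get
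\begin{equation}\label{side}
\sum\MI(U_W;c\mid c_{<I})\approx0.
\end{equation}

\emph{Step 3: The subcodes.} Let $\widetilde L_W\subseteq\F^W$ be the preimage of $V_W$, and let $D^I=D^*_I\cap\prod_{W\subseteq I}\widetilde L_W$. These groups are random. Given $(c_{<I},U_W)$, the word $c_W$ lies in one coset of $\widetilde L_W$. Also $H(c_W\mid c_{<I})\ge H(S_W\mid c_{<I})+H(c_W\mid c_{<W})$. So (\ref{gibbs}) and (\ref{side}) give $\sum\E\log Z(\widetilde L_W)\gtrsim h+Q_e+\eta\dim D^*$. As $\dim\widetilde L_W=\dim V_W+\dim D^*_W$,
\begin{equation}\label{first}
\sum\E\bigl(\log Z(\widetilde L_W)-\dim\widetilde L_W\bigr)\gtrsim Q_e-(1-\eta)\dim D^*.
\end{equation}

Similarly, given $c_{<I}$ and all $U_W$ with $W\subseteq I$, the word $c_I$ lies in one coset of $D^I$. The $U_W$ are independent given $c$, so their joint information about $c$ is at most the sum of the individual ones. Hence
$$Q_b\ge\sum_I\E\bigl(\log Z(D^I)-\eta\dim D^I\bigr)\ge Q_e+\eta\Bigl(\dim D^*-\sum_I\E\dim D^I\Bigr)-O_q(\xi'N).$$
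Thus $\sum_I\E\dim D^I\approx\dim D^*$. Substitute this in (\ref{first}), together with $Q_e\ge\sum_K\log Z(D_K)-\eta\dim D$, and fix an outcome that is at least as good as the average. This is the claim with $\widetilde L_W$ in place of $L_W$. Finally, $L_W\subseteq\widetilde L_W$, and $\log Z(L)-\dim L$ does not decrease when $L$ is replaced by a subgroup.
\end{proof}

\subsection{The Potential}

Fix $\rho,\gamma\in(0,1)$ and $0<\varepsilon\le\rho\gamma/40$.

\begin{definition}
For a subgroup $L\subseteq\F^m$, a vector $v\in[-\varepsilon,\varepsilon]^m$ and a real number $\beta$, let
$$u_{L,v}(\beta)=\varphi_L(\beta+v)+\rho\sum_{i=1}^m(\beta+v_i)+\varepsilon\beta^2m-\frac1\varepsilon\sum_{i=1}^mv_i^2,$$
where $\beta+v=(\beta+v_i)_i$. Define
$$\Psi(L)=\max_v\,\min_{\beta\ge2\varepsilon}u_{L,v}(\beta)\quad\text{and}\quad\Lambda(L)=\Psi(L)-(1+\varepsilon)\dim L.$$
\end{definition}

The number $\Psi(L)$ is a perturbed Chernoff bound for the words of weight at most $\rho m$. The perturbation is only needed in Appendix \ref{app}.

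\begin{lemma}\label{psi}
The following hold.
\begin{enumerate}
\item $0\le\Psi(L)\le\dim L+4\varepsilon m$.
\item If $L$ has codimension $d$ in $L_1\times\dots\times L_J$, then $\Lambda(L)\ge\sum_j\Lambda(L_j)+\varepsilon d$.
\item Every coset of $L$ has at most $q^{\Psi(L)}$ words of weight at most $\rho m$.
\end{enumerate}
\end{lemma}
\begin{proof}
For Item 1, take $v=0$ for the lower bound and $\beta=2\varepsilon$ for the upper bound. For Item 2, concatenate the optimal vectors $v$ of the $L_j$ and use (\ref{coset}), which gives $\Psi(L)\ge\sum_j\Psi(L_j)-d$. For Item 3, the number of such words is at most $q^{\varphi_L(\beta)+\rho\beta m}\le q^{u_{L,0}(\beta)}$, for every $\beta$.
\end{proof}

Let $\mathcal K(N)$ be the family of all subgroups of the truncations $\C_I$ with $|I|=N$. These families are closed under taking subgroups and truncations. For $n\mid m\mid N$ and $D\in\mathcal K(N)$, define the \emph{potential}
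$$\Theta_m(D)=(1-\varepsilon)\dim D+\sum_{B\in\Pa(m)}\Lambda(D|_B).$$
By Item 2, $\Theta_m\le\Theta_{m'}$ if $m\mid m'$, and $\Theta_m(D)\le\sum_I\Theta_m(D_I)$ for any partition into intervals of lengths divisible by $m$. By Fekete's lemma, $\max_{D\in\mathcal K(N)}\Theta_m(D)/N$ tends to its infimum $\theta(m)$ as $N\to\infty$. Put $\theta=\sup_m\theta(m)$.

\begin{proposition}\label{listbound}
The lists in Theorem \ref{main} have size at most $q^{(\theta+2\varepsilon+o(1))N}$.
\end{proposition}
\begin{proof}
Fix $\xi>0$. Choose $M\mid M_1\mid M_2\mid\cdots$ growing so fast that $\Theta_{M_a}\le(\theta+\xi)M_b$ on $\mathcal K(M_b)$, for all $a<b$. Apply Proposition \ref{count} with $\eta=\varepsilon$ and $D=\C_I$, where $g_B$ is the indicator of the ball of radius $\rho M$ around $y_B$, for $B\in\Pa(M)$. We may assume that $M_J\mid N$, at the cost of a constant factor. The list has size at most $Z(D)\le\prod_KZ(D_K)$, and $\log Z(L_W)\le\Psi(L_W)$ by Item 3. So the logarithm of its size is at most the sum of the potentials $\Theta_{M_a}$ of the subgroups given by the proposition, plus $(2\varepsilon+\xi)N$. This is at most $(\theta+2\varepsilon+2\xi)N$.
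\end{proof}

\section{Low-Weight Codewords from Positive Potential}\label{light}

This section proves the following.

\begin{proposition}\label{lightword}
If $\theta>6\varepsilon$, then $\overline\delta(\C)\le(\rho+9\gamma)/(1-\gamma)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\rho>0$. Choose $\gamma$ with $(\rho+9\gamma)/(1-\gamma)<\overline\delta(\C)$, and take $\varepsilon\le\zeta/9$. Then $\theta\le6\varepsilon$, and Proposition \ref{listbound} applies.
\end{proof}

We pass to a subcode of maximal potential, show that almost all of its states have a light continuation, and then build a codeword whose states are almost uniform. We need the following lemma on block codes, proven in Appendix \ref{app}.

\begin{lemma}\label{local}
There is $r_0=r_0(q,\rho,\gamma,\varepsilon)>0$ such that the following holds for every $m_0$ and every sufficiently large multiple $m$ of $m_0$. Call the members of $\Pa(m_0)$ \emph{cells}. Call a subgroup $A\subseteq\F^m$ \emph{regular} if it has codimension at most $r_0m$ in the product of its projections on the cells, and
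\begin{equation}\label{stable}
\Psi(A)-\Psi(A')\ge\varepsilon\dim(A/A')\quad\text{for all subgroups }A'\subseteq A.
\end{equation}
To every subgroup $A\subseteq\F^m$ one can assign a probability measure $\nu_A$ on $A$, a subgroup $P_A\subseteq A$ and a union of cells $\Omega_A$, so that:
\begin{enumerate}
\item Every coset of $P_A$ in $A$ has measure at least $1/(2[A:P_A])$, and the projection of $P_A$ outside $\Omega_A$ is a direct product over cells.
\item Every coset of a subgroup $L\subseteq A_1\times\dots\times A_J$ has measure at most $2^Jq^{\Psi(L)-\sum_j\Psi(A_j)}$ under $\prod_j\nu_{A_j}$.
\item If $A$ is regular, then $|\Omega_A|\le\gamma m$, and $\nu_A$ is supported on words of weight at most $(\rho+\gamma)m$.
\end{enumerate}
\end{lemma}

\subsection{An Extremal Subcode}

Assume that $\theta>6\varepsilon$. The parameters are chosen in the following order. Put $r'=\gamma r_0\varepsilon^2/6$, and choose $m_0$ with $\theta(m_0)>\max\{6\varepsilon,\theta-r'\}$. Put
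$$\kappa=\frac{\gamma^2}{2m_0\ln q},\qquad\xi=\frac{\gamma\varepsilon\kappa}8,\qquad\Theta_m^+=\Theta_m+\frac\varepsilon2\,\Theta_{m_0}.$$
For multiples $m$ of $m_0$, define $\theta^+(m)$ and $\theta^+$ from $\Theta^+_m$ as before. Then $\theta^+\ge\theta(m_0)>6\varepsilon$. Choose $m\ge1/\xi$, large enough for Lemma \ref{local}, with $\theta^+(m)\ge\theta^+-\xi$. Choose $m=M_0\mid M_1\mid\dots\mid M_{J'}$, with $J'$ large in terms of $q,\gamma,\varepsilon,\xi$, such that
\begin{equation}\label{scales}
\Theta^+_{M_a}\le(\theta^++\xi)M_b\quad\text{on }\mathcal K(M_b),\text{ for all }0\le a<b\le J'.
\end{equation}
Finally, let $N$ be any large multiple of $M_{J'}$, and let $D$ maximize $\Theta_m^+$ on $\mathcal K(N)$. Thus $\Theta_m^+(D)\ge(\theta^+-\xi)N$. Write $A_B=D|_B$ for $B\in\Pa(m)$.

\begin{lemma}\label{extremal}
All but a fraction $\gamma$ of the groups $A_B$ are regular. Moreover, for any $a<b$ and any $D^I$, $L_W$ and $\Delta$ as in Proposition \ref{count},
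\begin{equation}\label{semistable}
\sum_W\Lambda(L_W)\le\sum_B\Lambda(A_B)+(1-\varepsilon/2)\Delta+2\xi N.
\end{equation}
\end{lemma}
\begin{proof}
Let $A'\subseteq A_B$ have codimension $d$. The words of $D$ with $c_B\in A'$ form a subgroup of codimension $d$. Passing to it lowers the dimension terms of $\Theta_m^+$ by at most $d$, and lowers no term $\Lambda$. By maximality, $\Lambda(A')-\Lambda(A_B)\le d$, which is (\ref{stable}).

For large $N$ we have $\Theta_m(D)\le(\theta+r')N$, while $\Theta_m^+(D)\ge(1+\varepsilon/2)(\theta-r')N$. Hence $\frac\varepsilon2(\Theta_m(D)-\Theta_{m_0}(D))\le3r'N$. By Item 2 of Lemma \ref{psi}, the codimensions of the $A_B$ in the products of their cell projections add up to at most $6r'N/\varepsilon^2=\gamma r_0N$. The first claim follows.

By (\ref{scales}), $\sum_I\Theta^+_{M_a}(D^I)\le\Theta_m^+(D)+2\xi N$. Also $\sum_I\Theta_{m_0}(D^I)\ge\Theta_{m_0}(D)-\Delta$. Subtracting $\varepsilon/2$ times the second inequality from the first gives (\ref{semistable}).
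\end{proof}

\subsection{Almost All States Have a Light Continuation}

For a union $K$ of intervals $B$, write $A_K=\prod_{B\subseteq K}A_B$. The states on $K$ of the words of $D$ lie in $A_K/D_K$.

\begin{lemma}\label{cover}
There are a scale $\ell=M_e$, with $e\le J(q,\xi,\varepsilon/2)$, and numbers $w_K\ge0$, for $K\in\Pa(\ell)$, with $\sum_Kw_K\le(\rho+5\gamma)N$, such that the following holds for all but a fraction $\gamma$ of the $K$. At most a fraction $q^{-\kappa\ell}$ of the cosets in $A_K/D_K$ have minimum weight above $w_K$.
\end{lemma}
\begin{proof}
Apply Proposition \ref{count} with $\eta=\varepsilon/2$ and $g_B=\nu_{A_B}$. By Item 2 of Lemma \ref{local} and $\dim L_W\le\dim A_W$,
$$\log Z(L_W)-\dim L_W\le\Lambda(L_W)-\sum_{B\subseteq W}\Lambda(A_B)-\dim A_W+|W|/m.$$
Together with (\ref{semistable}), this yields
\begin{equation}\label{flat}
\sum_K\log\bigl([A_K:D_K]\,Z(D_K)\bigr)\le4\xi N.
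\end{equation}
Let $\nu$, $P$ and $\Omega$ be the products, or the union, of the objects of Lemma \ref{local} over $B\subseteq K$. The function $f(y)=[A_K:D_K]\,\nu(y+D_K)$ has mean $1$ on $A_K$, and the term of $K$ in (\ref{flat}) is $\log\max f\ge0$. So $\max f\le q^{\kappa\ell/2}$ for all but a fraction $8\xi/\kappa\le\gamma$ of the $K$. Fix such a $K$.

By Item 1, $f$ has mean at least $2^{-\ell/m}$ on every coset of $P$. Hence its support has density more than $q^{-\kappa\ell}$ in every such coset. Outside $\Omega$, a uniform word $y$ of the coset has independent cells. Let $\operatorname{dist}(y)$ be its Hamming distance, outside $\Omega$, to the support of $f$. By McDiarmid's inequality \cite{mcd}, $\operatorname{dist}$ deviates from its mean by $\gamma\ell/2$ or more, in a given direction, with probability at most $\exp(-\gamma^2\ell/(2m_0))=q^{-\kappa\ell}$. It vanishes with larger probability, so its mean is below $\gamma\ell/2$. Therefore $\Pr[\operatorname{dist}\ge\gamma\ell]\le q^{-\kappa\ell}$.

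If $\operatorname{dist}(y)<\gamma\ell$, then $y+D_K$ contains a word of weight at most
$$w_K=\gamma\ell+|\Omega|+\max\{\wt(x):\nu(x)>0\}.$$
A regular $A_B$ contributes at most $(\rho+2\gamma)m$ to the last two terms, and any other at most $2m$. This gives the bound on $\sum_Kw_K$.
\end{proof}

It is essential that $\kappa$ was fixed before $\xi$. We will only make the states uniform up to an entropy loss $O(\xi/\varepsilon)$ per coordinate.

\subsection{A Greedy Encoder with Almost Uniform States}

Build a random word $c\in D$ from left to right, one window $K\in\Pa(\ell)$ at a time. Fix a word of minimum weight in each coset of $D_K$, and let $c_K$ be the chosen word of the current state $S_K$. With probability $\gamma$, add to it a uniform element of $D_K$; in this case we say that $K$ is \emph{refreshed}. The random choices, or \emph{coins}, of different windows are independent.

\begin{lemma}\label{uniform}
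It holds that $\sum_K\bigl(\dim(A_K/D_K)-H(S_K)\bigr)\le4\xi N/\varepsilon$.
\end{lemma}
\begin{proof}
If $I$ is an interval made of windows, then $c_I$ is a function of $S_I$ and the coins of $I$, and these coins are independent of $c_{<I}$. So if $I$ is partitioned into such intervals $W$, the states $S_W$ and the coins of $I$ determine $S_I$. It follows that $H(S_I)\le\sum_WH(S_W)$. Thus $H_i=\sum_{W\in\Pa(M_i)}H(S_W)$ is non-increasing for $i\ge e$, and lies in $[0,N]$. Choose $h$ with $(1-\gamma)^h\le\xi$. As $J'$ is large, there is $a\ge e$ with $H_a-H_{a+1}\le\xi N/h$.

Let $W\subseteq I$ have lengths $M_a$ and $M_{a+1}$. Put $L_W=D_I|_W$, split $S_W$ as in (\ref{split}), and condition on a value of $S_{W^-}$. Then $Y_W$ depends only on the coins of $W^-$, so it is independent of $X_W$.

A sum of $h$ independent copies of $Y_W$ is $T_W(x)$, where $x\in D_{W^-}$ is a sum of $h$ independent copies of $c_{W^-}-x_0$. We claim that
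\begin{equation}\label{noise}
H(T_W(x))\ge(1-\xi)\dim(L_W/D_W).
\end{equation}
Let $K_1,\dots,K_s$ be the windows of $W^-$. Let $V_j$ be the image under $T_W$ of the words that vanish before $K_j$, and let $V_{s+1}=0$. Then $T_W(x)\bmod V_j$ is determined by the coins before $K_j$. Given those coins, with probability at least $1-\xi$ some copy is refreshed at $K_j$. In that event, $T_W(x)\bmod V_{j+1}$ is uniform on a coset of $V_j/V_{j+1}$. The chain rule gives (\ref{noise}), because $V_1=L_W/D_W$.

Now apply (\ref{kv}), average over $S_{W^-}$ and sum over $W$. Since $\sum_WH(X_W\mid S_{W^-})=H_{a+1}$ and $\sum_WH(S_W\mid S_{W^-})\le H_a$, we obtain
$$(1-\xi)\Bigl(\sum_W\dim L_W-\dim D\Bigr)\le H_{a+1}+h(H_a-H_{a+1})\le H_e+\xi N.$$
By (\ref{semistable}) with $\Delta=0$ and Item 2 of Lemma \ref{psi}, $\sum_W\dim L_W\ge\sum_B\dim A_B-2\xi N/\varepsilon$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lightword}]
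For a window $K$ as in Lemma \ref{cover}, let $p_K$ be the probability that $S_K$ has minimum weight above $w_K$. Such states have density at most $q^{-\kappa\ell}$, so
$$p_K\kappa\ell\le\dim(A_K/D_K)-H(S_K)+1.$$
By Lemma \ref{uniform}, $\sum_Kp_K\ell\le(4\xi/\varepsilon+1/\ell)N/\kappa\le\gamma N$. The refreshed windows and the exceptional windows of Lemma \ref{cover} each add at most $\gamma N$ to the expected weight. Hence $\E\wt(c)\le(\rho+8\gamma)N$.

It remains to see that $c$ starts early. The numbers $\Theta_m^+(D_K)/\ell$ are at most $\theta^++\xi$, and their average is at least $\theta^+-\xi$. When $D_K=0$, the number is at most $5\varepsilon<\theta^+-\varepsilon$. So $D_K=0$ for at most a fraction $2\xi/\varepsilon\le\gamma/4$ of the windows. In any other window, $c_K\ne0$ with conditional probability at least $\gamma/2$. Thus $c$ is nonzero in its first $\gamma N$ coordinates, with probability tending to $1$ as $N\to\infty$.

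For large $N$, some outcome has this property and weight at most $(\rho+9\gamma)N$. It lies in a truncation of $\C$, so $\mathrm d_j^c\le(\rho+9\gamma)N$ whenever $n(j+1)\le(1-\gamma)N$. As $N$ is an arbitrary large multiple of $M_{J'}$, we are done.
\end{proof}

\section{Further Considerations}\label{further}

\subsection{Finite Memory}

The proof uses $\C$ only through the families $\mathcal K(N)$. We may let these contain the truncations of all $(n,k)$ codes with $\mathrm d_j^c\ge\delta n(j+1)$ for every $j\ge j_0$. For $\rho<\delta$, Theorem \ref{main} then holds for all these codes at one length $N$. By K\"onig's lemma, there is $j_1$ such that, if a code satisfies the inequality only for $j_0\le j\le j_1$, its truncations of length $N$ still lie in $\mathcal K(N)$. List sizes are submultiplicative, so the bound holds for such a code at all multiples of $N$. Thus the theorem applies to convolutional codes and LRCCs of finite memory whose column distances grow for long enough.

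\subsection{Nonlinear Codes}

Linearity cannot be dropped from Theorem \ref{main}. Fix a rational $\rho\in(0,1/2)$. Take a tree code with binary input and relative distance close to $1$ over a large alphabet \cite{schulman}. Replace its letters by binary words of relative weight $\rho$ whose pairwise relative distances are close to $2\rho(1-\rho)$. The resulting tree code has relative distance above $\rho$, and all its codewords lie in the list around the zero word.

\subsection{Open Questions}

Our proof gives no usable bound on the length at which lists become small, and the window length $M$ is fixed while $N$ grows. We do not know whether the lists are in fact polynomial, or whether $M$ may be a constant fraction of $N$.

\appendix

\section{A Lemma on Light Measures on Block Codes}\label{app}

In this appendix we prove Lemma \ref{local}. For a subgroup $A\subseteq\F^m$, fix $v$ attaining $\Psi(A)$. Write $u=u_{A,v}$ and $\varphi(\beta)=\varphi_A(\beta+v)$, and let $\beta^*$ minimize $u$ on $[2\varepsilon,\infty)$. By convexity,
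\begin{equation}\label{convex}
u(\beta)\ge\Psi(A)+\varepsilon(\beta-\beta^*)^2m\qquad(\beta\ge2\varepsilon).
\end{equation}

Let $\mathbb P_\beta$ be the law on sets $E$ proportional to $\pi_{\beta+v}(E)|A^E|$. This is a random-cluster measure. Any law on sets \emph{induces} a measure on $A$, by choosing a uniform word of $A^E$. The measure $\mu_\beta$ induced by $\mathbb P_\beta$ is $\mu_\beta(x)=q^{-\varphi(\beta)}\prod_{x_i\ne0}q^{-\beta-v_i}$. Its mean weight $w(\beta)=-\varphi'(\beta)$ is non-increasing.

We have $|A^{E\cup E'}||A^{E\cap E'}|\ge|A^E||A^{E'}|$, which is the FKG lattice condition. We use two standard consequences \cite[Sec.~2.2]{grimmett}. Increasing functions of $E$ are positively correlated. Also, the conditional law of $E$ given some of its coordinates is stochastically increasing in those coordinates. Note that $\mathbb P_\beta$ has an increasing density with respect to $\mathbb P_{\beta'}$ when $\beta\le\beta'$.

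\emph{Step 1: A criterion for Item 2.} It suffices to construct $\nu_A$ so that, for every $\beta\ge2\varepsilon$,
\begin{equation}\label{dom}
\nu_A\le2q^{u(\beta)-\Psi(A)}\mu,
\end{equation}
where $\mu$ is induced by a law with increasing density with respect to $\mathbb P_\beta$.

Indeed, let $L\subseteq A=\prod_jA_j$, with corresponding functions $u_j$. Concatenate the vectors of the $A_j$ into $v$, and let $\beta$ minimize $u_{L,v}$. The product of the measures $\mu$ is induced by a law with increasing density with respect to $\mathbb P_\beta$. It gives a coset of $L$ mass at most the mean of $|L^E|/|A^E|$. This function is decreasing, because $A^E/L^E$ embeds in $A^{E'}/L^{E'}$ for $E\subseteq E'$. By FKG and (\ref{erasure}), the mass is at most $q^{\varphi_L(\beta+v)-\varphi_A(\beta+v)}$. Item 2 follows, since $\sum_ju_j(\beta)+\varphi_L(\beta+v)-\varphi_A(\beta+v)=u_{L,v}(\beta)\le\Psi(L)$.

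If $A$ is not regular, let $\nu_A$ be uniform, let $P_A=A$ and let $\Omega_A$ be everything. Then (\ref{dom}) holds, with $E$ always the full set. From now on $A$ is regular. Put
$$\sigma=\varepsilon\gamma/10,\qquad\tau=\sigma\gamma/40,\qquad\alpha=\varepsilon\tau^2,\qquad r_1=r_0/\gamma,\qquad\beta_0=\beta^*-2\tau.$$

\emph{Step 2: The subgroup $P_A$.} Map the projection of $A$ on each cell into the quotient by $A$ of the product of these projections. This quotient has dimension at most $r_0m$. Add cells to $\Omega_A$ as long as some cell enlarges the group generated by the chosen images by dimension more than $r_1m_0$. Then $|\Omega_A|\le\gamma m$. In every other cell, the elements that map into the final group form a subgroup of codimension at most $r_1m_0$. Let $P=P_A$ consist of the words of $A$ that lie in these subgroups outside $\Omega_A$. Any choice of elements in these subgroups extends to a word of $A$. So $P$ projects onto their product, and $\dim(A/P)\le r_1m$.

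\emph{Step 3: We show that $w(\beta^*-3\tau)\le(\rho+\gamma/2)m$.} We perturb $v$ in three ways.

First, $|v_i|\le\varepsilon/2$. Otherwise, moving $v_i$ towards $0$ would increase $u$ uniformly, since the terms other than the last are together $1$-Lipschitz in $v_i$.

Second, comparison with $\beta=2\varepsilon$ shows that the minimizing $\beta$ is at most $2/\rho$, for every admissible $v$. For small $s>0$,
$$u_{A,v+s}(\beta)=u(\beta+s)-2\varepsilon\beta sm-\frac{2s}\varepsilon\sum_iv_i-O(s^2).$$
Maximality gives $-\sum_iv_i/\varepsilon\le2\varepsilon m/\rho$.

Third, let $S$ be a union of cells with $|S|\le\alpha m$, and obtain $v'$ by lowering $v$ by $\sigma$ on $S$. Then $|u_{A,v'}-u|\le3\sigma|S|\le\alpha m$. The minimizer $\beta'$ of $u_{A,v'}$ satisfies $u_{A,v'}(\beta')\le\Psi(A)\le u(\beta')$. So $\beta'\le\beta^*+\tau$ by (\ref{convex}), and
$$\varphi_A(\beta'+v')-\varphi_A(\beta'+v)\le\sigma\Bigl(\rho|S|+\frac\sigma\varepsilon|S|-\frac2\varepsilon\sum_{i\in S}v_i\Bigr).$$
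By (\ref{coset}), we may replace $A$ by the product of its cell projections, with error at most $r_0m$. The left side then becomes a sum over the cells of $S$. By convexity, each term does not increase when $\beta'$ is replaced by $\beta^*+\tau$. For large $m$, the coordinates can be partitioned into at most $3/\alpha$ such sets $S$. Summing over them and returning to $A$,
$$\varphi(\beta^*+\tau-\sigma)-\varphi(\beta^*+\tau)\le\sigma\bigl(\rho+\sigma/\varepsilon+4\varepsilon/\rho\bigr)m+4r_0m/\alpha.$$
The left side is at least $(\sigma-4\tau)w(\beta^*-3\tau)\ge\sigma w(\beta^*-3\tau)-4\tau m$. Each of $\sigma/\varepsilon$, $4\varepsilon/\rho$ and $4\tau/\sigma$ is at most $\gamma/10$. The claim follows when $r_0$ is small.

\emph{Step 4: We show that $\mathbb P_{\beta_0}[A^E+P=A]\ge q^{-C_1r_1m}$.} Here $C_1$ and all implied constants depend only on $q,\rho,\gamma,\varepsilon$.

Let $P\subseteq V\subsetneq A$ and $d=\dim(A/V)\le r_1m$. Put $V_E=A^E+V$ and $\chi(E)=\dim(V_E/V)$. Both are increasing in $E$. If $\beta'$ minimizes $u_{V,v}$, then (\ref{stable}) and (\ref{coset}) give
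$$d\ge\varphi_A(\beta'+v)-\varphi_V(\beta'+v)\ge\varepsilon d+u(\beta')-\Psi(A).$$
For $r_1\le\alpha$, (\ref{convex}) yields $\beta'\ge\beta^*-\tau$. The middle term equals $-\log\E_{\beta'}q^{-\chi}\le\E_{\beta'}\chi$. Therefore $\E_\beta\chi\ge\varepsilon d$ for all $\beta\in[\beta_0,\beta^*-\tau]$.

As $0\le\chi\le d$, some $\beta$ in this range has $-\frac{d}{d\beta}\E_\beta\chi\le d/\tau$. Let $E_i$ be the indicator of $i\in E$. This derivative is $\sum_i\Cov(E_i,\chi)\ln q/(1-q^{-\beta-v_i})$, whose terms are nonnegative. So $\sum_i\Cov(E_i,\chi)\le2d/\tau$.

Condition on $E_{<i}$, and let $\Delta_i$ be the difference between the means of $\chi$ for $E_i=1$ and for $E_i=0$. Under a monotone coupling of these two cases, the groups $V_E$ differ with probability at most $\Delta_i/\log2$. Hence the information between the bit $E_i$ and $V_E$ is at most $\Delta_i$. Since $\varepsilon\le\beta+v_i\le2/\rho+1$, the conditional probability of $E_i=1$ is bounded away from $0$ and $1$. So $\Delta_i=O(\Cov(E_i,\chi\mid E_{<i}))$. The conditional means of $E_i$ and $\chi$ are increasing in $E_{<i}$, so by FKG the mean of this conditional covariance is at most $\Cov(E_i,\chi)$. By the chain rule,
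$$H(V_E)=\sum_i\MI(E_i;V_E\mid E_{<i})=O(d).$$

We have $\chi\ge\varepsilon d/2$ with probability at least $\varepsilon/2$. By Markov's inequality, $V_E$ takes a value of probability below $q^{-4H(V_E)/\varepsilon}$ with probability at most $\varepsilon/4$. So there is $V'$ with $\dim(V'/V)\ge\varepsilon d/2$ and $\mathbb P_\beta[V_E\supseteq V']\ge q^{-O(d)}$. The event is increasing, so the same bound holds under $\mathbb P_{\beta_0}$.

Start from $V=P$ and repeat with $V'$ in place of $V$ until $A$ is reached. The codimensions decrease geometrically, and the intersection of the events implies $A^E+P=A$. The claim follows from FKG.

\emph{Step 5: The measure.} Let $\nu'$ be induced by $\mathbb P_{\beta_0}$ conditioned on $A^E+P=A$. It is uniform modulo $P$, and $\nu'\le q^{C_1r_1m}\mu_{\beta_0}$. Let $\nu_A$ be $\nu'$ conditioned on
$$(\rho+2\varepsilon\beta_0)m\le\wt(x)\le(\rho+\gamma)m.$$
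To estimate the removed mass, we use the identity
\begin{equation}\label{ratio}
\log\frac{\mu_{\beta_0}(x)}{\mu_\beta(x)}=u(\beta)-u(\beta_0)+(\beta_0-\beta)\bigl((\rho+\varepsilon\beta_0+\varepsilon\beta)m-\wt(x)\bigr).
\end{equation}
If $\beta_0<2\varepsilon$, we omit the lower constraint on the weight. Otherwise $u(\beta_0)\ge\Psi(A)+4\alpha m$ by (\ref{convex}), and (\ref{ratio}) with $\beta=\beta^*$ shows that the words violating it have $\mu_{\beta_0}$-mass at most $q^{-4\alpha m}$. By Step 3, the words violating the upper constraint have mass at most
$$q^{\varphi(\beta_0-\tau)-\varphi(\beta_0)-\tau(\rho+\gamma)m}\le q^{-\tau\gamma m/2}.$$
Choose $r_0$ so small that also $(C_1+1)r_1<\min\{4\alpha,\tau\gamma/2\}$. For large $m$, the removed $\nu'$-mass is at most $\frac12q^{-r_1m}\le1/(2[A:P])$. This proves Items 1 and 3, and shows that $\nu_A\le2\nu'$.

It remains to check (\ref{dom}). For $\beta\ge\beta_0$, take $\mu=\nu'$. For $2\varepsilon\le\beta<\beta_0$, take $\mu=\mu_\beta$. On the support of $\nu_A$ the last term of (\ref{ratio}) is at most $0$, so
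$$\nu_A\le2q^{C_1r_1m+u(\beta)-u(\beta_0)}\mu_\beta\le2q^{u(\beta)-\Psi(A)}\mu_\beta.$$
This completes the proof of Lemma \ref{local}. \qed

\end{document}
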